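\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.4in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{eg}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[On a question of Jorgensen]{On a question of Jorgensen about self-extensions over complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

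\begin{abstract}
Over a regular local ring, a module $M$ with $\Ext^n(M,M)=0$ has projective dimension less than $n$. In 2008 Jorgensen asked whether this remains true for modules of finite projective dimension over complete intersections, and he proved that it does when $n=2$. We show that the answer is negative for every $n\geq 3$. Our examples are locally free on the punctured spectrum of a factorial complete intersection with an isolated singularity, and their projective dimension can be any integer from $n+1$ to $2n-2$. The case $n=1$ is left open.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $R$ is a commutative Noetherian local ring with maximal ideal $\fm$, modules are finitely generated, and $(-)^{\ast}=\Hom_R(-,R)$. Our terminology is that of \cite{EG}, and the zero module has infinite depth.

The purpose of this paper is to construct modules $M$ over complete intersections such that $\Ext^n_R(M,M)=0$ although $n<\pd_R(M)<\infty$; see Theorem \ref{main} and Examples \ref{eg1}, \ref{eg2} and \ref{eg3}. The problem comes from the rigidity theory of Auslander, Lichtenbaum, Huneke and Wiegand. Recall that $M$ is \emph{Tor-rigid} if, for every module $N$, the vanishing of $\Tor^R_i(M,N)$ for one $i$ forces its vanishing for all larger $i$. Auslander \cite{Au} and Lichtenbaum \cite{Li} proved that every module over a regular local ring is Tor-rigid. This has the following consequence.

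\begin{thm}\label{jot} (Jothilingam \cite{Jot}) Let $R$ be regular, let $M$ be an $R$-module and let $n\geq 1$. If $\Ext^n_R(M,M)=0$, then $\pd_R(M)<n$.
\end{thm}

Over a singular complete intersection some hypothesis on $M$ is needed: over $k[\![x,y]\!]/(xy)$, the cyclic module defined by $x$ has no self-extensions of odd degree. Avramov and Buchweitz \cite{AB} showed that, over any complete intersection, the vanishing of $\Ext^n_R(M,M)$ for one even $n$ makes $\pd_R(M)$ finite. In degree two, the full conclusion of Theorem \ref{jot} holds.

\begin{thm}\label{jor} (Jorgensen \cite{Jor}) Let $R$ be a complete intersection and let $M$ be an $R$-module. If $\Ext^2_R(M,M)=0$, then $\pd_R(M)<2$.
\end{thm}

These results lead to the question that concerns us; see also \cite[Question 1.1]{HM}.

\begin{ques}\label{q} (Jorgensen \cite{Jor}) Let $R$ be a complete intersection, let $M$ be an $R$-module of finite projective dimension and let $n\geq 1$. If $\Ext^n_R(M,M)=0$, must $\pd_R(M)<n$?
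\end{ques}

The answer is affirmative whenever $M$ is Tor-rigid, by Jothilingam's argument. In particular it is affirmative over hypersurfaces in unramified regular local rings; see \cite{Li,Dao}. Further partial results were obtained in 2026 by Holanda and Miranda-Neto \cite{HM}.

A counterexample to Question \ref{q} must therefore be a module of finite projective dimension that is not Tor-rigid. Heitmann \cite{He} found such a module over a ring that is not a complete intersection. Whether one exists over a complete intersection is recorded as a long-standing problem by Celikbas and Takahashi \cite[Section 2]{CT}, in their study of the second rigidity theorem of Huneke and Wiegand \cite{HW}. Question \ref{q} asks for more than a failure of rigidity, however. To exhibit such a failure one may adapt a second module to $M$, whereas in Question \ref{q} both arguments of $\Ext$ change whenever $M$ does. We prove the following.

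\begin{thm}\label{intro} Let $k$ be an infinite field and let $d\geq 4$. There is a $d$-dimensional local complete intersection $R$ over $k$, factorial and with an isolated singularity, that has the following property. For all integers $n$ and $p$ with
$$n<p\leq \min\{2n-2,\,d\},$$
there is an $R$-module $M$, locally free on the punctured spectrum, such that
$$\pd_R(M)=p \qquad\text{and}\qquad \Ext^n_R(M,M)=0.$$
In particular, Question \ref{q} has a negative answer for every $n\geq 3$.
\end{thm}

Thus Theorem \ref{jor} extends to no higher degree. The codimension need not grow with $n$: codimension ten suffices for every $n\geq 3$; see Example \ref{eg2}.

The proof makes the two ends of the free resolution of $M$ independent of each other. We find a module $A$ of finite length such that the end of a resolution can be prescribed at will, while its beginning is arranged so that $\Tor^R_i(M,A)=0$. We then prescribe the end to be the dual of a resolution of $A$, which identifies $\Ext^n_R(M,M)$ with $\Tor^R_i(A,M)$. Section 2 carries this out. It requires a pair of modules of finite length, which we construct in Section 3.

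Our method does not reach $n=1$. That case is akin to the Huneke--Wiegand conjecture, which predicts that a torsion-free module $M$ with $\Ext^1_R(M,M)=0$ over a one-dimensional Gorenstein domain is free. The conjecture was disproved by Pham \cite{Ph} and by Christensen, Gerko and Iyengar \cite{CGI}. It remains open for complete intersections, and we do not settle it here.

\section{Main result and examples}

A module $H$ satisfies $(S_i)$ if $\depth_{R_\fp}(H_\fp)\geq \min\{i,\dim(R_\fp)\}$ for every prime ideal $\fp$. This condition is preserved by extensions, and over a Cohen-Macaulay ring it holds for every $i$th syzygy. We begin with a standard construction; cf.\ \cite[Chapter 3]{EG}.

\begin{rmk}\label{push} Let $R$ be Gorenstein and let $H$ satisfy $(S_i)$ for some $i\geq 1$. Then $H$ is torsionless, so a set of generators of $H^\ast$ defines an exact sequence
$$0\to H\xrightarrow{\ \iota\ } T\to H'\to 0$$
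with $T$ free. We call $H'$ a \emph{pushforward} of $H$. It has the following properties.
\begin{enumerate}[\rm(i)]
\item Every map from $H$ to a free module factors through $\iota$, and $\Ext^1_R(H',R)=0$. Both statements hold because $\iota^\ast$ is surjective.
\item $H'$ satisfies $(S_{i-1})$. Indeed, if $H_\fp$ is zero or maximal Cohen-Macaulay, then so is $H'_\fp$, since $\Ext^j_{R_\fp}(H'_\fp,R_\fp)=0$ for all $j\geq 1$. Otherwise $\depth_{R_\fp}(H_\fp)\geq i$, and the depth lemma applies.
\item If $H_\fp$ is free, then so is $H'_\fp$, since the sequence splits at $\fp$ by (i).
\end{enumerate}
\end{rmk}

Our main result reads as follows.

\begin{thm}\label{main} Let $R$ be a Gorenstein local ring of dimension $d$, let $I$ be an $\fm$-primary ideal and set $A=R/I$. Let $i\geq 1$, and let $X$ be an $R$-module satisfying these conditions:
\begin{enumerate}[\rm(i)]
\item There is a surjection $X\to A$.
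\item $\Ext^1_R(X,A)=0$.
\item $\grade_R(X)\geq i+1$.
\end{enumerate}
Then:
\begin{enumerate}[\rm(1)]
\item For each module $G$ satisfying $(S_i)$, there is a module $M$ such that $\Tor^R_i(M,A)=0$ and, for all $j\geq 2$,
$$\Ext^{j+i}_R(M,-)\cong \Ext^j_R(G,-),\qquad \Tor^R_{j+i}(M,-)\cong \Tor^R_j(G,-).$$
\item For each $n$ with $i+2\leq n\leq d-i$, there is a module $M$ such that
$$\pd_R(M)=n+i,\qquad \Ext^n_R(M,M)=0,\qquad \Tor_i^R(M,A)=0.$$
If $X$ has finite length, then $M$ can be taken to be locally free on the punctured spectrum.
\end{enumerate}
\end{thm}

The hypotheses cannot be met over a regular ring, by Theorem \ref{jot}, when part (2) applies. The next proposition, proved in Section 3, shows that they can be met over complete intersections.

\begin{prop}\label{pair} Let $k$ be a field, let $d\geq 2$ and set $m=d+2$. Let $Q$ be the polynomial ring over $k$ in the $3m$ variables
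$$x_1,\dots,x_m,\qquad g_{11},\dots,g_{1m},\qquad g_{21},\dots,g_{2m},$$
and let $\fn$ be the ideal they generate. Write $(x)=(x_1,\dots,x_m)$, and set
$$f_1=\sum_{j=1}^m x_jg_{1j},\qquad f_2=\sum_{j=1}^m x_jg_{2j}.$$
There is an integer $r\geq 1$ with the following property. Let $\varepsilon_1,\varepsilon_2$ and $\varepsilon_{\alpha j}$, for $\alpha=1,2$ and $1\leq j\leq m$, be any elements of $(x)\fn^r$. Set
$$R=Q_\fn/(f_1+\varepsilon_1,\ f_2+\varepsilon_2,\ g_{\alpha j}^2+\varepsilon_{\alpha j})\qquad\text{and}\qquad A=R/(x)R.$$
Then $A$ has finite length, and there is an $R$-module $X$ of finite length that surjects onto $A$ and satisfies $\Ext^1_R(X,A)=0$.

If $k$ is infinite, then the elements $\varepsilon$ can be chosen so that $R$ is a complete intersection of dimension $d$ and codimension $2d+6$ with an isolated singularity.
\end{prop}

We now give the examples. The first one proves Theorem \ref{intro}.

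\begin{eg}\label{eg1} Let $k$ be infinite, let $d\geq 4$, and let $R$ be a complete intersection with an isolated singularity as in Proposition \ref{pair}. As $d\geq 4$, the ring $R$ is factorial by Grothendieck's theorem \cite[XI, 3.14]{SGA2}. Suppose $n<p\leq\min\{2n-2,d\}$, and set $i=p-n$. Then $1\leq i$ and $i+2\leq n\leq d-i$. Moreover $\grade_R(X)=d\geq i+1$. Hence Theorem \ref{main}(2) gives a module $M$, locally free on the punctured spectrum, with $\pd_R(M)=p$ and $\Ext^n_R(M,M)=0$.
\end{eg}

\begin{eg}\label{eg2} Let $k$ be infinite, and let $R_0$, $A_0$ and $X_0$ be given by the last part of Proposition \ref{pair} in dimension two. So $R_0$ is a normal complete intersection of codimension ten. Given $n\geq 3$, let $R$ be the localization of $R_0[t_1,\dots,t_{n-1}]$ at the ideal generated by the $t_j$ and the maximal ideal of $R_0$. Then $R$ is a normal complete intersection of dimension $n+1$ and codimension ten.

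Let $A$ be $A_0$ with each $t_j$ acting as zero, and set $X=X_0\otimes_{R_0}R$. Then $X$ has grade two and surjects onto $A$. As $R$ is flat over $R_0$, we have $\Ext^1_R(X,A)\cong\Ext^1_{R_0}(X_0,A_0)=0$. Theorem \ref{main}(2), with $i=1$, gives a module $M$ with $\pd_R(M)=n+1$ and $\Ext^n_R(M,M)=0$.
\end{eg}

\begin{eg}\label{eg3} Let $k$ be any field and let $d\geq 4$. In the notation of Proposition \ref{pair}, set
$$R=Q_\fn/(f_1+x_1^{r+1},\ f_2+x_2^{r+1},\ g_{\alpha j}^2).$$
The radical of the defining ideal is generated by $x_1$, $x_2$ and the $g_{\alpha j}$. Thus $R$ is a complete intersection of dimension $m-2=d$. As in Example \ref{eg1}, it has modules $M$ with $\pd_R(M)=p$ and $\Ext^n_R(M,M)=0$ whenever $n<p\leq \min\{2n-2,d\}$.
\end{eg}

Before proving Theorem \ref{main}, we record how $\Tor$ against $A$ is realized as $\Ext$. The module below is an Auslander transpose of a syzygy of $A$; cf.\ \cite{AuBr}.

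\begin{obs}\label{obs} Let $R$ be Gorenstein of dimension $d$, and let $A$ be a nonzero module of finite length with free resolution $L_\bullet$. Let $n,i\geq 1$ with $n+i\leq d$, and set $G=\coker(L_{n-1}^\ast\to L_n^\ast)$. Since $\Ext^j_R(A,R)=0$ for $j<d$, the sequence
$$0\to L_0^\ast\to L_1^\ast\to\cdots\to L_{n+i}^\ast$$
is exact. Hence $G$ is an $i$th syzygy, and $0\to L_0^\ast\to\cdots\to L_n^\ast$ is a free resolution of $G$. In particular $\pd_R(G)\leq n$. Applying $\Hom_R(-,W)$ to this resolution gives the complex $L_n\otimes_RW\to\cdots\to L_0\otimes_RW$. Therefore, for every module $W$,
$$\Ext^j_R(G,W)\cong\Tor^R_{n-j}(A,W)\qquad\text{for } 1\leq j\leq n.$$
Finally, $L_\bullet$ is split exact on the punctured spectrum, so $G$ is locally free there.
\end{obs}

The idea of replacing the beginning of a free resolution while keeping its end is familiar from a theorem of Bruns \cite{Br}. In the proof below we do this so as to make one $\Tor$ module vanish.

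\begin{proof}[Proof of Theorem \ref{main}]
(1) Let $(F_\bullet,\partial)$ be a free resolution of $X$, and set $N=\coker(\partial_1^\ast)$. By (iii), the sequence $0\to F_0^\ast\to F_1^\ast\to\cdots\to F_{i+1}^\ast$ is exact. So there is an exact sequence
\begin{equation}\label{eqN}
0\to F_0^\ast\xrightarrow{\ \partial_1^\ast\ }F_1^\ast\to N\to 0,
\end{equation}
and $N$ is an $i$th syzygy. By (ii), the complex $F_0^\ast\otimes_RA\to F_1^\ast\otimes_RA\to F_2^\ast\otimes_RA$ is exact. This says that the map $N\to F_2^\ast$ induced by $\partial_2^\ast$ is injective after tensoring with $A$.

By (i), we can lift the composite surjection $F_0\to X\to A=R/I$ to a map $\lambda\colon F_0\to R$. As $I\subseteq\fm$, the map $\lambda$ is surjective; choose $e\in F_0$ with $\lambda(e)=1$. Since $\lambda(\partial_1(F_1))\subseteq I$, we have
\begin{equation}\label{eqI}
\partial_1^\ast(\lambda)\in IF_1^\ast.
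\end{equation}

Let $\gamma_1,\dots,\gamma_s$ generate $G$, and define
$$\phi\colon (F_0^\ast)^{\oplus s}\to G,\qquad (\mu_1,\dots,\mu_s)\mapsto\sum_{l=1}^s\mu_l(e)\gamma_l.$$
Pushing out the direct sum of $s$ copies of \eqref{eqN} along $\phi$ gives an exact sequence
\begin{equation}\label{eqH}
0\to G\to H\to N^{\oplus s}\to 0.
\end{equation}
The element of $(F_0^\ast)^{\oplus s}$ with $\lambda$ in position $l$ and zeros elsewhere is sent by $\phi$ to $\gamma_l$. By \eqref{eqI}, its image in $(F_1^\ast)^{\oplus s}$ lies in $I(F_1^\ast)^{\oplus s}$. These two images are identified in $H$, so $\gamma_l\in IH$. Hence $G\subseteq IH$, and $H\otimes_RA\to N^{\oplus s}\otimes_RA$ is an isomorphism. It follows that the composite
\begin{equation}\label{eqinj}
H\to N^{\oplus s}\to (F_2^\ast)^{\oplus s}
\end{equation}
is injective after tensoring with $A$.

Both $G$ and $N$ satisfy $(S_i)$, hence so does $H$. By Remark \ref{push}(ii) we can take $i$ successive pushforwards
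$$0\to H_{j-1}\to T_j\to H_j\to 0\qquad (1\leq j\leq i),$$
where $H_0=H$. Set $M=H_i$. By Remark \ref{push}(i), the map \eqref{eqinj} factors through $H\to T_1$. So $H\otimes_RA\to T_1\otimes_RA$ is injective, and
$$\Tor^R_i(M,A)\cong\Tor^R_1(H_1,A)=0.$$
Finally, $H$ is an $i$th syzygy of $M$, and $\pd_R(N)\leq 1$. Thus \eqref{eqH} gives
$$\Ext^{j+i}_R(M,-)\cong\Ext^j_R(H,-)\cong\Ext^j_R(G,-)\qquad\text{for } j\geq 2,$$
and likewise for $\Tor$.

(2) Let $G$ be the module of Observation \ref{obs}. It satisfies $(S_i)$, so part (1) provides a module $M$ with $\Tor_i^R(M,A)=0$. We have $\Ext^j_R(M,-)=0$ for $j>n+i$, while
$$\Ext^{n+i}_R(M,R)\cong\Ext^n_R(G,R)\cong A\neq 0.$$
Hence $\pd_R(M)=n+i$. Since $n-i\geq 2$, part (1) and Observation \ref{obs} give
$$\Ext^n_R(M,M)\cong\Ext^{n-i}_R(G,M)\cong\Tor^R_i(A,M)=0.$$

Suppose $X$ has finite length. Then $\partial_1$ is a split surjection on the punctured spectrum, so $N$ is locally free there. The same holds for $G$, hence for $H$ by \eqref{eqH}, and hence for $M$ by Remark \ref{push}(iii).
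\end{proof}

\begin{rmk} The least dimension in which Question \ref{q} fails for some $n\geq 2$ is four. Indeed, Theorem \ref{jor} rules out $n=2$, and $3\leq n\leq\pd_R(M)<\infty$ forces $n<\pd_R(M)\leq \dim(R)$, because Nakayama's lemma shows that $\Ext^p_R(M,M)\neq 0$ for $p=\pd_R(M)$. We do not know the least possible codimension.
\end{rmk}

We close the section with two consequences for Tor-rigidity. The first shows that the vanishing of $\Tor^R_1(M,A)$ places no restriction on $\Tor^R_j(M,-)$ for $j\geq 3$.

\begin{cor}\label{cor1} Let $R$ and $A$ be as in Example \ref{eg1}. For every $R$-module $W$ there is an $R$-module $M$ such that $\Tor^R_1(M,A)=0$ and $\Tor^R_j(M,-)\cong\Tor^R_j(W,-)$ for all $j\geq 3$.
\end{cor}

\begin{proof} Apply Theorem \ref{main}(1), with $i=1$, to a first syzygy $G$ of $W$.
\end{proof}

The second concerns tensor products. Over a regular local ring, two nonzero modules with torsion-free tensor product are Tor-independent \cite{Au,Li}. Finite projective dimension is not enough to extend this to complete intersections.

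\begin{cor}\label{cor2} Let $R$ and $A=R/I$ be as in Example \ref{eg1}, with $d\geq 5$. There is a torsion-free module $M$ with $\pd_R(M)=4$ such that $M\otimes_RI$ is torsion-free and $\Tor^R_3(M,I)\neq 0$. In particular, $M$ is not Tor-rigid.
\end{cor}

\begin{proof} Take $M$ from Theorem \ref{main}(2) with $i=1$ and $n=3$. It is locally free on the punctured spectrum and has depth $d-4\geq 1$, so it is torsion-free. As $\Tor^R_1(M,A)=0$, the module $M\otimes_RI$ embeds in $M$. The last differential in the minimal free resolution of $M$ has entries in $\fm$, so after tensoring with $A$ it kills the socle. Hence $\Tor^R_3(M,I)\cong\Tor^R_4(M,A)\neq 0$.
\end{proof}

\section{Construction of the modules of finite length}

In this section we prove Proposition \ref{pair}, and we keep its notation. We start with a module over the variables $x_j$ and define the action of the variables $g_{\alpha j}$ by hand. Constructions of this kind, over a ring defined by one bilinear equation, go back to Dutta, Hochster and McLaughlin \cite{DHM}. The gain from using two equations is that each added generator accounts for two cycles.

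Set
$$S=k[x_1,\dots,x_m],\qquad A=k[g_{\alpha j}]/(g_{\alpha j}^2),\qquad B=A[x_1,\dots,x_m]/(f_1,f_2).$$
These rings are graded, with all variables in degree one. We have $B/(x)B=A$, and $A$ is an Artinian Gorenstein ring that vanishes in degrees greater than $2m$.

Let $W$ be a $B$-module. A \emph{cycle} of $W$ is a tuple $u=(u_1,\dots,u_m)\in W^{\oplus m}$ with $\sum_jx_ju_j=0$. We call a cycle \emph{trivial} if it is a sum of boundaries of the Koszul complex on $x_1,\dots,x_m$ with coefficients in $W$ and of tuples
$$(g_{\alpha 1}w,\dots,g_{\alpha m}w)\qquad (w\in W,\ \alpha=1,2).$$
The following is the first step of Tate's construction \cite{Ta}.

\begin{obs}\label{cycles} For a $B$-module $W$, we have $\Tor^B_1(W,A)=0$ if and only if every cycle of $W$ is trivial.

Indeed, suppose that $\sum_jx_jb_j=c_1f_1+c_2f_2$ in $A[x_1,\dots,x_m]$. Then the tuple $(b_j-c_1g_{1j}-c_2g_{2j})_j$ is a relation on the regular sequence $x_1,\dots,x_m$, so it is a Koszul boundary. Thus every cycle of $B$ is trivial. This gives a presentation of the ideal $(x)B$, and it identifies $\Tor_1^B(W,A)=\ker((x)B\otimes_BW\to W)$ with the cycles of $W$ modulo the trivial ones.
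\end{obs}

We also need some modules of finite length with few relations.

\begin{obs}\label{band} For $e,\nu\geq 1$, let $\Phi_e(\nu)$ be the $e\times(e+m-1)$ matrix over $S$ whose $l$th row has the entries $x_1^\nu,\dots,x_m^\nu$ in columns $l,\dots,l+m-1$ and zeros elsewhere. Its cokernel is killed by a power of $(x)$.

Indeed, let $\fp$ be a prime ideal of $S$ not containing $(x)$, and let $j$ be least with $x_j\notin\fp$. Modulo $\fp$, the columns $j,\dots,j+e-1$ form a triangular matrix with $x_j^\nu$ on the diagonal. So the cokernel vanishes at $\fp$.
\end{obs}

\begin{proof}[Proof of Proposition \ref{pair}]
In Steps 1--4 we construct a $B$-module $X$ of finite length that surjects onto $A$ and has $\Tor^B_1(X,A)=0$. In Steps 5 and 6 we pass to $R$.

\smallskip
\emph{Step 1: a module that surjects onto $A$.} Let $C_0=B/\fn^{2m+2}B$, and let $V$ be its component of degree $2m+1$. Then $\fn V=0$, and the natural surjection $\pi_0\colon C_0\to A$ kills $V$. A homogeneous cycle of $C_0$ with entries of degree at most $2m$ lifts to a cycle of $B$, so it is trivial. Hence every cycle of $C_0$ is the sum of a trivial cycle and an element of $V^{\oplus m}$. Every element of $V^{\oplus m}$ is a cycle. Set
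$$t=\dim_k(V^{\oplus m}),\qquad a=t+2m-2,\qquad b=a+m-1.$$
With these choices, $t+(b+m-1)=2a$.

\smallskip
\emph{Step 2: adding generators.} Let $C_1=\coker\Phi_b(1)$, viewed as a $B$-module on which each $g_{\alpha j}$ acts as zero. It has finite length by Observation \ref{band}. Its standard generators $v_1,\dots,v_b$ give a basis of $C_1/(x)C_1$. Its first Koszul homology module is $\Tor^S_1(C_1,k)$, which has dimension at most $b+m-1$.

Set $C=C_0\oplus C_1$, and extend $\pi_0$ to $C$ by zero on $C_1$. By Step 1 and the preceding count, there are $2a$ cycles
$$u^{\alpha l}=(u^{\alpha l}_1,\dots,u^{\alpha l}_m)\qquad(\alpha=1,2,\ 1\leq l\leq a)$$
of $C$, some possibly zero, with these properties:
\begin{enumerate}[\rm(a)]
\item Every cycle of $C$ is the sum of a trivial cycle and a $k$-linear combination of the $u^{\alpha l}$.
\item Each entry $u^{\alpha l}_j$ is killed by $\pi_0$ and by all of the variables $g_{\beta h}$.
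\end{enumerate}

\smallskip
\emph{Step 3: making all cycles trivial.} Let $E=C\oplus S^{\oplus a}$ as an $S$-module, and let $e_1,\dots,e_a$ be the basis of the second summand. Define $S$-linear operators $g_{\alpha j}$ on $E$ by keeping the given action on $C$ and setting
$$g_{\alpha j}\,e_l=u^{\alpha l}_j.$$
By (b), any product of two of these operators kills $S^{\oplus a}$. So the operators commute and square to zero. Also $f_\alpha e_l=\sum_jx_ju_j^{\alpha l}=0$, because $u^{\alpha l}$ is a cycle. Thus $E$ is a $B$-module and $C$ is a submodule. By (b) again, the map $\pi\colon E\to A$ that is $\pi_0$ on $C$ and zero on $S^{\oplus a}$ is $B$-linear. It is surjective.

Since $x_1,\dots,x_m$ is a regular sequence on $S^{\oplus a}$, every cycle of $E$ differs from a cycle of $C$ by a Koszul boundary. Each $u^{\alpha l}=(g_{\alpha 1}e_l,\dots,g_{\alpha m}e_l)$ is trivial in $E$. Hence (a) and Observation \ref{cycles} give $\Tor_1^B(E,A)=0$.

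\smallskip
\emph{Step 4: passing to finite length.} Choose $\nu\geq 1$ such that $x_j^\nu C=0$ for all $j$. The matrix $\Phi_a(\nu)$ has $a+m-1=b$ columns; denote them by $p_1,\dots,p_b\in S^{\oplus a}$. Set
$$w_h=v_h+p_h\in E\quad(1\leq h\leq b),\qquad D=\sum_{h=1}^bSw_h,\qquad X=E/D.$$
We have $g_{\alpha j}v_h=0$. We also have $g_{\alpha j}p_h=0$, since the entries of $p_h$ kill $C$. Hence $D$ is a $B$-submodule of $E$, and $X$ is a $B$-module. As $\pi(w_h)=0$ for all $h$, the map $\pi$ induces a surjection $X\to A$.

There is an exact sequence of $S$-modules $C\to X\to\coker\Phi_a(\nu)\to 0$. By Observation \ref{band}, the module $X$ is therefore finite-dimensional over $k$ and killed by a power of $(x)$. The $g_{\alpha j}$ square to zero, so $\fn^rX=0$ for some $r\geq 1$. This is the integer $r$ of the statement.

By Step 3 there is an exact sequence
$$0\to\Tor_1^B(X,A)\to D/(x)D\to E/(x)E.$$
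The space $D/(x)D$ is spanned over $k$ by the classes of $w_1,\dots,w_b$. Their images in
$$E/(x)E=C_0/(x)C_0\oplus C_1/(x)C_1\oplus k^{\oplus a}$$
are the classes of $v_1,\dots,v_b$, which are linearly independent. So $D/(x)D\to E/(x)E$ is injective, and $\Tor_1^B(X,A)=0$.

\smallskip
\emph{Step 5: changing the equations.} Set $\fa=(x)\fn^r$, and let $R$ be as in the statement. The equations of $R$ and of $B_\fn$ agree modulo $\fa$, so $R/\fa R=B_\fn/\fa B_\fn$. In particular $R/(x)R=A$, and $X$ is an $R$-module that surjects onto $A$. Since $\fn^rX=0$, we have identifications
$$(x)R\otimes_RX=\big((x)R/\fa R\big)\otimes_QX=\big((x)B_\fn/\fa B_\fn\big)\otimes_QX=(x)B\otimes_BX,$$
compatible with the multiplication maps to $X$. Taking kernels gives
$$\Tor_1^R(X,A)\cong\Tor_1^B(X,A)=0.$$
As $A$ is an Artinian Gorenstein ring, it is isomorphic to its own Matlis dual over $R$. Hence $\Ext^1_R(X,A)$ is the Matlis dual of $\Tor_1^R(X,A)$, and it vanishes.

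\smallskip
\emph{Step 6: isolated singularities.} Assume that $k$ is infinite. Let $c=2m+2$ be the number of equations, and let $U\subset\mathbb{A}^{3m}_k$ be the complement of the zero locus of $(x)$. Let $\Lambda\subset\fa$ be the $k$-span of the monomials $x_j^{r+1}$ and $x_j^{r+1}y$, where $1\leq j\leq m$ and $y$ runs over all of the variables. We choose the tuple $\varepsilon$ in $\Lambda^{\oplus c}$.

Fix a geometric point $z$ of $U$. Some $x_j$ is nonzero at $z$, so after extending scalars the elements of $\Lambda$ realize all values and first derivatives at $z$. Call $\varepsilon$ \emph{bad at $z$} if the $c$ equations vanish at $z$ and their Jacobian matrix has rank less than $c$ there. This is a closed condition on $\varepsilon$ of codimension $c+(3m-c+1)=3m+1$. Since $\dim U=3m$, the tuples that are bad at some point of $U$ lie in a proper closed subset of the affine space $\Lambda^{\oplus c}$. Choose a $k$-rational $\varepsilon$ outside this subset.

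The scheme defined by the resulting equations is smooth of dimension $3m-c=d$ at each of its points in $U$. Outside $U$ the equations reduce to $g_{\alpha j}^2=0$, so the origin is its only point there. By Krull's height theorem, every irreducible component through the origin has dimension at least $d$. Such a component therefore meets $U$ and has dimension exactly $d$. Thus $R$ is a complete intersection of dimension $d$ that is regular on its punctured spectrum. All of its equations lie in $\fn^2$, so its codimension is $c=2d+6$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} M. Auslander, \emph{Modules over unramified regular local rings}, Illinois J. Math. \textbf{5} (1961), 631--647.

\bibitem{AuBr} M. Auslander and M. Bridger, \emph{Stable module theory}, Mem. Amer. Math. Soc. \textbf{94} (1969).

\bibitem{AB} L. L. Avramov and R.-O. Buchweitz, \emph{Support varieties and cohomology over complete intersections}, Invent. Math. \textbf{142} (2000), 285--318.

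\bibitem{Br} W. Bruns, \emph{``Jede'' endliche freie Aufl\"osung ist freie Aufl\"osung eines von drei Elementen erzeugten Ideals}, J. Algebra \textbf{39} (1976), 429--439.

\bibitem{CT} O. Celikbas and R. Takahashi, \emph{On the second rigidity theorem of Huneke and Wiegand}, arXiv:1805.02204.

\bibitem{CGI} L. W. Christensen, A. Gerko and S. B. Iyengar, \emph{Some non-principal rigid ideals in Gorenstein domains of dimension one}, arXiv:2608.21666.

\bibitem{Dao} H. Dao, \emph{Decent intersection and Tor-rigidity for modules over local hypersurfaces}, Trans. Amer. Math. Soc. \textbf{365} (2013), 2803--2821.

\bibitem{DHM} S. P. Dutta, M. Hochster and J. E. McLaughlin, \emph{Modules of finite projective dimension with negative intersection multiplicities}, Invent. Math. \textbf{79} (1985), 253--291.

\bibitem{EG} E. G. Evans and P. Griffith, \emph{Syzygies}, London Math. Soc. Lecture Note Ser. \textbf{106}, Cambridge University Press, 1985.

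\bibitem{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem{He} R. C. Heitmann, \emph{A counterexample to the rigidity conjecture for rings}, Bull. Amer. Math. Soc. \textbf{29} (1993), 94--97.

\bibitem{HM} R. Holanda and C. B. Miranda-Neto, \emph{Finite projective dimension and a question of Jorgensen}, arXiv:2604.24500.

\bibitem{HW} C. Huneke and R. Wiegand, \emph{Tensor products of modules and the rigidity of Tor}, Math. Ann. \textbf{299} (1994), 449--476.

\bibitem{Jor} D. A. Jorgensen, \emph{Finite projective dimension and the vanishing of $\Ext_R(M,M)$}, Comm. Algebra \textbf{36} (2008), 4461--4471.

\bibitem{Jot} P. Jothilingam, \emph{A note on grade}, Nagoya Math. J. \textbf{59} (1975), 149--152.

\bibitem{Li} S. Lichtenbaum, \emph{On the vanishing of Tor in regular local rings}, Illinois J. Math. \textbf{10} (1966), 220--226.

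\bibitem{Ph} S. Pham, \emph{A counterexample to the Huneke--Wiegand conjecture}, arXiv:2609.07615.

\bibitem{Ta} J. Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. \textbf{1} (1957), 14--27.

\end{thebibliography}

\end{document}
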